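\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ep}{\hfill{\vrule height 10pt width 8pt depth 0pt}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\title{Absolutely Continuous Spectrum of\\ Periodically Driven Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider Schr\"odinger operators in dimensions one and two whose potential is real analytic and periodic in both space and time. We prove that the Floquet operator has purely absolutely continuous spectrum and that every state propagates ballistically, for all amplitudes and all periods. To do so, we show that almost every Bloch fiber has pure point spectrum and that the group velocity vanishes almost nowhere.
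\end{abstract}

\section{Introduction}

Crystals driven periodically in time are studied in several areas of physics. They describe electrons in a superlattice or in graphene under a laser field, \cite{hol, oa}, cold atoms in shaken optical lattices, \cite{eck}, and light in arrays of helical waveguides, \cite{rech}. Their long time behavior is governed by the Floquet operator, the unitary propagator over one period. Without driving, the spectrum of a periodic Schr\"odinger operator is purely absolutely continuous by the theorem of Thomas, \cite{tho, kuc}, and the motion is ballistic, \cite{ak}. It is natural to ask whether this survives the driving. In the tight binding approximation it does not: for suitable amplitudes of an alternating field the band collapses and transport stops, \cite{dk}.

For the Schr\"odinger equation itself, the question has to our knowledge remained open even in dimension one. The Floquet operator is still fibered over the quasi-momentum, but all the bands are folded onto the unit circle, where they accumulate everywhere. Hence neither analytic perturbation theory nor the analytic Fredholm theorem, on which the argument of Thomas rests, applies to the fibers. The available results concern either effective descriptions on long but finite time scales, see \cite{sw}, or a single fiber, that is, a driven particle on a torus. On the circle, absence of absolutely continuous spectrum was proved for smooth driving in \cite{how2}, see also \cite{joy}. Pure point spectrum was obtained by KAM methods for small driving and non resonant frequencies, see \cite{bel, ds} and, in higher dimension, \cite{ek}. These results do not determine the spectral type on the whole space.\\

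We answer the question for real analytic potentials in dimensions one and two, with no condition on the amplitude, the period or the lattice. The models and their fibered representation are described in Section \ref{models}. Our main result is Theorem \ref{main} in Section \ref{secmain}: almost every fiber has pure point spectrum, the group velocity is almost everywhere non zero, and the Floquet operator is purely absolutely continuous. In Section \ref{app} we deduce that all states propagate ballistically and that the spectrum fills the circle. We also show there that exact band collapse never occurs for these crystals in an alternating field. Dimensions $d\geq3$, apart from separable models, and potentials which are merely smooth are not covered.

The group velocity is also central to the approach of Asch, Bourget and Joye \cite{abj} to fibered unitary operators, which builds on \cite{gn}. There the fibers are finite matrices, and the group velocity provides a positive commutator away from a discrete set of thresholds. We use the sign of the velocity on finite blocks of our infinite fibers, in two ways. For real quasi-momenta it moves the eigenvalues of different blocks apart. For complex quasi-momenta it bounds the resolvent of a block. The second use lets us continue a band with vanishing velocity into the complex domain, past the resonances which accumulate on it, until it contradicts the bound of Thomas.

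Several ingredients are borrowed. The clustering of resonant sites, Lemma \ref{chain}, is due to Bourgain, \cite{bou1, bou2}. The elimination of double resonances in Section \ref{secpp} follows the theory of Anderson localization, \cite{vdk, bou2}, and the use of subharmonic determinants goes back to \cite{cs}, see also \cite{bou2}. Bands defined on Cantor sets were used to construct absolutely continuous spectrum at high energy for quasi-periodic operators in \cite{kps}. In that regime the velocity is large. The main point here, Proposition \ref{noflat}, is to control it for all bands, without any small parameter.

\section{Driven Crystals}\label{models}

\subsection{The Floquet Operator}

Throughout, $d\in\{1,2\}$, $\Gamma\subset\bR^d$ is a lattice, $T>0$ and $\omega=2\pi/T$. The dual lattice is $\Gamma^*=\{n;\ n\cdot\Gamma\subset2\pi\bZ\}$, and $\cB$ is a closed fundamental parallelepiped of $\Gamma^*$.

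\begin{defin}
A driven crystal is a family
\[H(t)=-\Delta+V(x,t)\quad\mbox{on }L^2(\bR^d),\]
where $V$ is real valued, real analytic on $\bR^{d+1}$, $\Gamma$-periodic in $x$ and $T$-periodic in $t$. We denote by $U(t)$ the propagator from time $0$ to time $t$, and call $U:=U(T)$ the Floquet operator.
\end{defin}

Subtracting from $V$ its average in $x$ multiplies $U(t)$ by a scalar phase. We therefore assume that this average vanishes for all $t$.

\subsection{Fibered Representation}

Let $K=-i\partial_t+H(t)$ on $L^2(\bR^d\times\bR/T\bZ)$. The operator $e^{-iTK}$ is unitarily equivalent to $1\otimes U$, \cite{how1, yaj}. Thus $U$ is purely absolutely continuous if $K$ is. With $D=-i\nabla$, the Bloch transform gives
\[U(t)\simeq\int_\cB^\oplus U_k(t)\,dk,\qquad K\simeq\int_\cB^\oplus K(k)\,dk,\]
where $U_k(t)$ is the propagator of $(D+k)^2+V$ on $L^2(\bR^d/\Gamma)$.

We expand in the functions $e^{i(n\cdot x+mt)}$, labelled by the sites $s=(n,m)$ of $\bL:=\Gamma^*\times\omega\bZ$. Then $K(k)$ acts on $l^2(\bL)$ by
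\begin{equation}\label{fiber}
\begin{aligned}
(K(k)\varphi)(s)&=E_s(k)\varphi(s)+\sum_{s'}\hat V(s-s')\varphi(s'),\\
E_s(k)&=m+(n+k)\cdot(n+k).
\end{aligned}
\end{equation}
This formula makes sense for $k\in\bC^d$. We have $\hat V(0,m)=0$, and by analyticity there is $a>0$ such that
\[R:=1+2\sum_{s}|\hat V(s)|e^{a|s|}<\infty.\]
The commutator $i[K,x]$ is fibered too. Its fiber is the velocity $\nabla K(k)$, the operator of multiplication by $2(n+k)$.

\begin{rem}\label{periodic}
A shift in $m$ shows that $K(k)\simeq K(k)+\omega$, so it suffices to study $\lambda\in[0,\omega]$. The eigenvectors $\varphi$ of $K(k)$, seen as periodic functions of $t$, are characterized by $U_k(t)\varphi(0)=e^{-i\lambda t}\varphi(t)$. The operator $K(k)$ has pure point spectrum iff $U_k(T)$ has.
\end{rem}

\section{Group Velocity of Floquet--Bloch Bands}\label{secmain}

In this section we prove that the thresholds of the family $K(k)$, meaning the eigenvalues with zero velocity, are negligible.

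\begin{thm}\label{main}
Let $H(t)$ be a driven crystal in dimension $d\in\{1,2\}$. Then
\begin{enumerate}
\item for almost every $k$, $K(k)$ has pure point spectrum, with eigenvalues of finite multiplicity and rapidly decaying eigenvectors,
\item for almost every $k$ and every eigenvalue $\lambda$ of $K(k)$, with eigenprojection $P$, there is $v(k,\lambda)\in\bR^d\setminus\{0\}$ such that
\[P\,\nabla K(k)\,P=v(k,\lambda)P,\]
\item the Floquet operator $U$ has purely absolutely continuous spectrum.
\end{enumerate}
\end{thm}

\begin{rems}
i) No period is excluded, and $V$ need not be small.\\
ii) Points 1 and 2 cannot hold in general for every $k$. For instance, point 2 fails for $V=0$ and $k=0$.
\end{rems}

We first collect estimates on finite blocks of $K(k)$. We then prove point 1, and finally turn to the velocity.

\subsection{General Estimates on Blocks}

We write $B(s,r)$ for the set of sites at Euclidean distance at most $r$ from $s$, and $\Lambda_N:=B(0,N)$. For $Q\subset\bL$, $K_Q(k)$ is the compression of $K(k)$ to $l^2(Q)$. The symbol $\lesssim$ hides constants independent of the scales $L,M,N$.

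\begin{defin}
A site $s$ is resonant at $(k,\lambda)\in\bC^d\times\bC$ if $|E_s(k)-\lambda|<R$.
\end{defin}

If $Q$ contains no resonant site, then $\|(K_Q(k)-\lambda)^{-1}\|\leq2$ by a Neumann series. For the other blocks we rely on the sign of the velocity.

\begin{lem}\label{velocity}
Let $Q,Q'\subset\bL$ be finite, $\eta>0$, and let $\xi\in\bR^d$ be a unit vector.
\begin{enumerate}
\item If $(n-n')\cdot\xi\geq1$ for all $s\in Q$, $s'\in Q'$, then
\[|\{k\in\cB;\ \dist(\sigma(K_Q(k)),\sigma(K_{Q'}(k)))\leq\eta\}|\lesssim|Q||Q'|\eta.\]
\item Let $\ell:\bR^d\to\bR$ be Lipschitz. There is $\rho_0$, depending on $\ell$ and $\cB$ only, such that if $n\cdot\xi\geq\rho\geq\rho_0$ on $Q$, then
\[|\{k\in\cB;\ \dist(\ell(k),\sigma(K_Q(k)))\leq\eta\}|\lesssim|Q|\eta/\rho.\]
\item Let $k,e\in\bR^d$ and $z,\lambda\in\bC$. If the numbers
\begin{equation}\label{imag}
2\im z\,\big((n+k)\cdot e+|e|^2\re z\big)-\im\lambda,\qquad s\in Q,
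\end{equation}
have the same sign and modulus at least $\eta$, then
\[\|(K_Q(k+ze)-\lambda)^{-1}\|\leq1/\eta.\]
This remains true if a real diagonal matrix is added to $K_Q$.
\end{enumerate}
\end{lem}
{\bf Proof.} On a line $k+t\xi$ the eigenvalues of $K_Q$ can be labelled analytically. Their derivatives are expectation values of $2(n+k+t\xi)\cdot\xi$. Hence the difference between an eigenvalue of $K_Q$ and one of $K_{Q'}$ has slope at least $2$ in case 1. The difference between an eigenvalue of $K_Q$ and $\ell$ has slope at least $\rho$ in case 2. Fubini's theorem gives both bounds. In case 3, the numbers (\ref{imag}) are the entries of the diagonal matrix $\im(K_Q(k+ze)-\lambda)$, which is therefore definite.\ep

\begin{lem}\label{chain}
Let $L\geq1$, and join two sites resonant at $(k,\lambda)$ when their distance is at most $2L$. Each connected component of this graph has $O(L^{18})$ sites, uniformly in $(k,\lambda)$.
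\end{lem}
{\bf Proof.} Put $\kappa=\re k$. Resonant sites satisfy $|m+|n+\kappa|^2-E|<R$ for some real $E$. So at most $r_0=O(1)$ of them share the same $n$. Moreover, two of them at distance at most $r$, $r\geq1$, satisfy
\begin{equation}\label{orth}
|(n+\kappa)\cdot(n'-n)|\lesssim r^2.
\end{equation}
Let $s$ lie in a component with more than $r_1=\lceil C_0L^2\rceil$ sites, where $C_0$ is large. Suppose that the sites within $r_1$ steps of $s$ have their $n$-coordinates on one line, with primitive direction $j\in\Gamma^*$. There are at least $r_1-r_0$ sites $s'$ within $r_1-r_0$ steps of $s$. Each of them is within $r_0$ steps of a site with a different $n$-coordinate, so $|(n'+\kappa)\cdot j|\lesssim L^2$ by (\ref{orth}). This leaves $O(L^2)$ possibilities for $s'$, with a constant independent of $C_0$, a contradiction. For $d=1$ the proof is complete.

For $d=2$ we obtain two independent vectors $j,j'\in\Gamma^*$ of length $O(L^3)$ whose scalar products with $n+\kappa$ are $O(L^6)$. As $|\det(j,j')|\gtrsim1$, we get $|n+\kappa|\lesssim L^9$. This holds for every site of the component, which proves the claim.\ep

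\begin{lem}\label{local}
Let $L$ be large, $\Lambda\subset\bL$, and let $\varphi$ be polynomially bounded on $\Lambda$, with $f:=(K_\Lambda(k)-\lambda)\varphi$ bounded. Let $s_0\in\Lambda$ and let $Q$ be a finite set with $B(s_0,L^{20})\cap\Lambda\subset Q\subset\Lambda$, such that $K_Q(k)-\lambda$ is invertible. Then
\[|\varphi(s_0)|\lesssim|Q|^{\frac12}\|(K_Q(k)-\lambda)^{-1}\|\Big(\|f\|_\infty+\sup_{r\in\Lambda}e^{-a\max(L,\,|r-s_0|-L^{20})}|\varphi(r)|\Big).\]
The same holds if some diagonal entries $E_s(k)$ are replaced by non resonant values.
\end{lem}
{\bf Proof.} Fix $s'\in\Lambda$. The function $u(s)=e^{-a|s-s'|}|\varphi(s)|$ attains its maximum. If it does so at a non resonant site, (\ref{fiber}) gives $R\max u\leq\|f\|_\infty+\frac R2\max u$. In all cases, therefore,
\begin{equation}\label{maxp}
|\varphi(s')|\leq2\|f\|_\infty+\sup_{r\ {\rm resonant}}e^{-a|r-s'|}|\varphi(r)|.
\end{equation}
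Consider $s_0$ together with the components of Lemma \ref{chain} which meet $B(s_0,2L)$, and let $Y$ be the $L$-neighborhood of this set. Then $Y\subset B(s_0,L^{20})$. A resonant site in $Y$ is at distance at least $L$ from $Y^c$, and a resonant site in $Y^c$ is at distance at least $L$ from $Y$. For $s\in Q$,
\[((K_Q-\lambda)1_Y\varphi)(s)=1_Y(s)f(s)+\sum_{s'\in\Lambda}\hat V(s-s')(1_Y(s')-1_Y(s))\varphi(s').\]
In the non zero terms of the sum, exactly one of $s,s'$ lies in $Y$. Hence $|s-s'|+|s'-r|\geq\max(L,\dist(r,Y))$ for every resonant $r$. Insert (\ref{maxp}), use the definition of $R$, and apply $(K_Q-\lambda)^{-1}$. Removing resonant sites does not affect the argument.\ep

\medskip
From now on $\delta:=10^{-4}$, and at scale $N$ we use Lemma \ref{local} with $L=N^{\delta/20}$. Note that $e^{-aL}$ is smaller than any power of $N$. Applying the lemma at a maximum of $|\varphi|$, we obtain:

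\begin{cor}\label{patch}
Fix $c>0$ and let $N$ be large. Suppose that for each $s_0\in\Lambda_N$ there is a set $Q$ with
\[B(s_0,N^\delta)\cap\Lambda_N\subset Q\subset\Lambda_N,\quad|Q|\leq N,\quad\|(K_Q(k)-\lambda)^{-1}\|\leq N^c.\]
Then $\|(K_{\Lambda_N}(k)-\lambda)^{-1}\|\leq N^{c+3}$. The same holds for the modified diagonals of Lemma \ref{local}.
\end{cor}

\subsection{Point Spectrum of the Fibers}\label{secpp}

We set $\tau_M:=\exp(-M^{1-2\delta})$.

\begin{prop}\label{pp}
For almost every $k\in\cB$, $K(k)$ has pure point spectrum, and each eigenvalue $\lambda\in[0,\omega]$, with eigenprojection $P$, has the following properties.
\begin{enumerate}
\item There is $C$ such that $|\varphi(s)|\leq Ce^{-|s|^{1-\delta}}\|\varphi\|$ for $\varphi\in\operatorname{Ran}P$. In particular $\nu:=\operatorname{rank}P$ is finite.
\item For all large integers $M$, $K_{\Lambda_M}(k)$ has exactly $\nu$ eigenvalues within $M^{-15}$ of $\lambda$, counted with multiplicity. They lie within $\tau_M$ of $\lambda$, and their total eigenprojection $P_M$ satisfies
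\[\|P_M\nabla K(k)P_M-P\nabla K(k)P\|\leq\tau_M.\]
\end{enumerate}
\end{prop}
{\bf Proof.} For an integer $N$, let $\cQ_N$ consist of the sets $B(s_0,N^\delta)\cap\Lambda_M$ with $s_0=(n_0,m_0)\in\Lambda_N$ and $M\in{\mathbb N}\cup\{\infty\}$. There are $O(N^4)$ such sets, each with $O(N^{3\delta})$ sites. By Lemma \ref{velocity}.1 and the Borel--Cantelli lemma, almost every $k$ has the following property for all large $N$: if the centers of $Q,Q'\in\cQ_N$ satisfy $|n_0-n_0'|\geq3N^\delta$, then
\begin{equation}\label{double}
\dist(\sigma(K_Q(k)),\sigma(K_{Q'}(k)))\geq N^{-10}.
\end{equation}
Fix such a $k$. For spectrally almost every $\lambda\in[0,\omega]$, the equation $K(k)\varphi=\lambda\varphi$ has a non zero polynomially bounded solution, \cite{ber}. Let $\lambda$ be any value with such a solution, and let $\varphi(s_*)\neq0$. Lemma \ref{local} at $s_*$ shows that, for large $N$, the block $B(s_*,N^\delta)$ has an eigenvalue within $N^{-10}/2$ of $\lambda$.

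Now let $|s_0|$ be large, $N=\lceil|s_0|\rceil$ and $Q=B(s_0,N^\delta)\cap\Lambda_M$. If $Q$ contains a resonant site, then $|m|\lesssim1+|n|^2$ at that site, so $|n_0|\gtrsim\sqrt N$ and (\ref{double}) applies to $Q$ and $B(s_*,N^\delta)$. In all cases $\|(K_Q(k)-\lambda)^{-1}\|\leq2N^{10}$. By Lemma \ref{local}, for $M\leq\infty$, any polynomially bounded $\psi$ on $\Lambda_M$ and all large $s_0\in\Lambda_M$,
\begin{equation}\label{apriori}
|\psi(s_0)|\lesssim N^{11}\Big(\|(K_{\Lambda_M}-\lambda)\psi\|_\infty+\sup_re^{-a\max(L,\,|r-s_0|-N^\delta)}|\psi(r)|\Big).
\end{equation}
Taking $\psi=\varphi$ shows that $\varphi$ decays faster than any power. So $\lambda$ is an eigenvalue, and the spectrum is pure point by Remark \ref{periodic}.

For point 1, let $w_\rho(s)=\exp(\min(|s|,\rho)^{1-\delta})$. By concavity,
\[w_\rho(s_0)\leq w_\rho(r)\exp(|s_0|^{-\delta}|r-s_0|).\]
Hence (\ref{apriori}) gives $w_\rho(s_0)|\varphi(s_0)|\leq\frac12\|w_\rho\varphi\|_\infty$ for all $s_0$ outside a ball which depends neither on $\rho$ nor on $\varphi\in\operatorname{Ran}P$. Thus $\|w_\rho\varphi\|_\infty\leq C\|\varphi\|$, and we let $\rho\to\infty$.

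For point 2, let $\psi$ be a normalized eigenvector of $K_{\Lambda_M}$ whose eigenvalue is within $M^{-15}$ of $\lambda$. By (\ref{apriori}), $|\psi(s)|\lesssim(1+|s|)^{-4}$ uniformly in $M$. These vectors therefore form a precompact subset of $l^2(\bL)$, and their limits as $M\to\infty$ lie in $\operatorname{Ran}P$. Orthonormal families have orthonormal limits, so there are at most $\nu$ such eigenvalues for large $M$.

Conversely, by point 1 the truncations to $\Lambda_M$ of unit vectors in $\operatorname{Ran}P$ solve the eigenvalue equation of $K_{\Lambda_M}$ up to $M^{O(1)}e^{-M^{1-\delta}}$. This produces $\nu$ eigenvalues within $\tau_M$ of $\lambda$. Together with the gap just established, it also gives $\|P_M-P\|\leq M^{O(1)}e^{-M^{1-\delta}}$. Since $\nabla K=O(M)$ on $\Lambda_M$, the last estimate follows from this bound and point 1.\ep

\begin{defin}
A branch is a compact set $S\subset\cB$ with a continuous function $\lambda:S\to[0,\omega]$ such that
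\begin{enumerate}
\item $\lambda(k)$ is an eigenvalue of $K(k)$, and the conclusions of Proposition \ref{pp} hold with constants and thresholds independent of $k\in S$,
\item the eigenprojection $P(k)$ is norm continuous on $S$, and its oscillation is at most $1/2$.
\end{enumerate}
Its group velocity is $v(k):=\nu^{-1}\tr(P(k)\nabla K(k)P(k))$.
\end{defin}

Enumerate the eigenvalues measurably, split $\cB$ according to the size of the constants, and apply Lusin's theorem. This gives countably many branches which contain, for almost every $k$, all the eigenvalues of $K(k)$ in $[0,\omega]$.

\begin{lem}\label{fh}
On a branch, $\lambda$ is the restriction of a Lipschitz function $\ell$ on $\bR^d$. For almost every $k\in S$, $\nabla\ell(k)=v(k)$ and $P(k)\nabla K(k)P(k)=v(k)P(k)$.
\end{lem}
{\bf Proof.} For $k,k'\in S$,
\[(\lambda(k')-\lambda(k))P(k')P(k)=P(k')\,(k'-k)\cdot(2n+k+k')\,P(k).\]
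Take the trace and use $\tr P(k')P(k)\geq\nu/4$. This shows that $\lambda$ is Lipschitz, so it has a Lipschitz extension $\ell$. It also shows that $\lambda$ is differentiable relative to $S$, with gradient $v$. At a density point of $S$, $k'$ can approach $k$ from any direction. Dividing the identity by $|k'-k|$ then gives the last claim.\ep

\subsection{Proof of Theorem \ref{main}}

The main step is the following.

\begin{prop}\label{noflat}
On any branch, $v(k)\neq0$ for almost every $k$.
\end{prop}

We argue by contradiction. By Lemma \ref{fh}, after shrinking $S$ we may assume for the rest of the proof that
\begin{equation}\label{flat}
|S|>0\quad\mbox{and}\quad P(k)\nabla K(k)P(k)=0\ \mbox{ for all }k\in S.
\end{equation}
We work at a single large integer scale $N$, with the parameters
\[h=N^{-9/20},\quad y=N^{-40},\quad q=\lceil N^{3\delta}\rceil,\quad W=N^{4\delta},\quad M=\lceil N^{10\delta}\rceil.\]
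We shall continue the band into a complex rectangle of size $h$, show that it is constant there up to a power of $\tau_N$, and prove that this is impossible.

\subsubsection{Choice of a Line}

Let $b_1,\dots,b_d$ be a basis of $\Gamma/2\pi$. If $d=1$ we put $e=b_1$. If $d=2$ we put $e=b_1+(p/q)b_2$, where the integer $p\in[0,q]$ is chosen so that
\begin{equation}\label{dioph}
|\det(j,e)|\geq c_0/q\quad\mbox{for all }j\in\Gamma^*,\ 0<|j|\leq2N^\delta.
\end{equation}
Such a $p$ exists for a small constant $c_0$. Indeed, $|\det(j,b_1)|+|\det(j,b_2)|\gtrsim1$, so each of the $O(N^{2\delta})$ vectors $j$ excludes at most one value of $p$. In both cases $1\lesssim|e|\lesssim1$ and $n\cdot e\in q^{-1}\bZ$ for $n\in\Gamma^*$.

For $s_0=(n_0,m_0)\in\Lambda_N$ with $|s_0|>M/2$, we call $Q=B(s_0,N^\delta)\cap\Lambda_N$ an {\it outer block}. It is {\it active} if it contains a site with $|m+|n|^2|\leq C_1(1+|n|)$. Here $C_1$ is chosen so that this inequality holds at every site which is resonant at some complex $(k,\lambda)$ with $\dist(k,\cB)\leq1$ and $|\lambda|\leq\omega+1$. Active blocks satisfy
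\[N^{5\delta}\lesssim|n_0|\lesssim N^{1/2},\]
and $O(N^\delta|n_0|)$ of them have a given $n_0$. An active block is {\it slow} if $|n_0\cdot e|\leq W$. There are no slow blocks if $d=1$.

\begin{lem}\label{line}
For large $N$ there is $k_0\in S$ such that, with $\lambda_0=\lambda(k_0)$,
\begin{enumerate}
\item $|\{t\in[-h,h];\ k_0+te\notin S\}|\leq h/50$,
\item every slow block satisfies
\[\dist(\lambda_0,\sigma(K_Q(k_0)))\geq\begin{cases}W^2h&\mbox{if }|n_0|\leq N^{1/4},\\ N^{-1/9}h&\mbox{if }|n_0|>N^{1/4}.\end{cases}\]
\end{enumerate}
\end{lem}
{\bf Proof.} Translations are continuous in $L^1$, so the set of $k_0\in S$ violating point 1 has measure $o(1)$. For point 2, apply Lemma \ref{velocity}.2 with $\xi=n_0/|n_0|$ and $\rho=|n_0|/2$. For a threshold $\eta$, the blocks with a given $n_0$ exclude a set of measure $O(N^{4\delta}\eta)$. There are $O(WX)$ values of $n_0$ with $|n_0\cdot e|\leq W$ and $|n_0|\leq X$. The total excluded measure is therefore
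\[\lesssim N^{8\delta}\big(N^{1/4}W^2h+N^{1/2-1/9}h\big)=o(1).\]
Since $|S|>0$, the lemma follows.\ep

\medskip
We abbreviate $K_Q[z]:=K_Q(k_0+ze)$ and $E_s[z]:=E_s(k_0+ze)$, and we define
\begin{align*}
G&:=\{z;\ |\re z|\leq h,\ y/2\leq\im z\leq h\},\\
\cD(z)&:=\{\lambda;\ |\re\lambda-\lambda_0|\leq h^{3/2},\ |\im\lambda|\leq h^{1/2}\im z\}.
\end{align*}

\subsubsection{Continuation of the Band}

\begin{lem}\label{outer}
For $z\in G$ and $\lambda\in\cD(z)$, every outer block satisfies
\[\|(K_Q[z]-\lambda)^{-1}\|\leq N^{41}.\]
\end{lem}
{\bf Proof.} We may assume that $Q$ contains a site $(n,m_1)$ which is resonant at $(k_0+ze,\lambda)$. Then $Q$ is active.

If $|n_0\cdot e|>W$, the numbers (\ref{imag}) have one sign and modulus at least $\im z$, so Lemma \ref{velocity}.3 applies.

If $Q$ is slow and $|n_0|\leq N^{1/4}$, then $\|K_Q[z]-K_Q[0]\|+|\lambda-\lambda_0|\lesssim Wh$, and Lemma \ref{line} gives the bound.

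Finally let $Q$ be slow with $|n_0|>N^{1/4}$. Let $(z',\lambda')$ range over the polydisc $|z'|\leq W^{-2}$, $|\lambda'-\lambda_0|\leq\omega/4$. Call {\it row} the set of sites of $Q$ with first coordinate $n$. The vector $n$ has a component $O(W)$ along $e$ and a component $\gtrsim N^{1/4}$ orthogonal to it. So (\ref{dioph}) gives $|n\cdot j|\gtrsim N^{1/4}/q$ for $j\in\Gamma^*$, $0<|j|\leq2N^\delta$. Comparing with the site $(n,m_1)$, we find that
\[|E_{s'}[z']-\lambda'|\geq N^{1/5}\quad\mbox{for all $s'\in Q$ outside the row.}\]
Let $s$ be a site of the row for which $E_s[0]$ is closest to $\lambda_0$. The other sites of the row satisfy $|E_{s'}[z']-\lambda'|\geq\omega/5$. The sites of the row are not coupled to each other, because $\hat V(0,m)=0$. Consequently $(K_{Q\setminus\{s\}}[z']-\lambda')^{-1}$ is $O(1)$, and its compression to the complement of the row is $O(N^{-1/5})$. The Schur complement at $s$ is thus
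\[\zeta(z',\lambda')=E_s[z']-\lambda'+g(z',\lambda'),\qquad g=O(N^{-1/5}),\]
where $g$ is holomorphic on the polydisc and real for real arguments. We have $\|(K_Q[z]-\lambda)^{-1}\|\lesssim1+|\zeta(z,\lambda)|^{-1}$.

By Cauchy's estimate, the first derivatives of $g$ are $O(N^{-1/6})$ on the polydisc of half the radii. With $u=2(n+k_0)\cdot e$, this gives
\begin{align*}
\im\zeta(z,\lambda)&=\big(u+O(N^{-1/6})\big)\im z,\\
\zeta(z,\lambda)&=\zeta(0,\lambda_0)+uz+O(N^{-1/6}h).
\end{align*}
If $|u|\geq N^{-1/8}$, the first formula yields $|\zeta|\gtrsim N^{-1/8}y$. Otherwise we use the second. As $1/\zeta(0,\lambda_0)$ is a matrix element of $(K_Q[0]-\lambda_0)^{-1}$, Lemma \ref{line} gives $|\zeta(0,\lambda_0)|\geq N^{-1/9}h$. This dominates the other two terms.\ep

\medskip
We next record what (\ref{flat}) implies for the blocks centered at the origin. Let $k\in S$, let $M'$ be a large integer, and let $|z|\leq M'^{-17}$, $|\lambda-\lambda(k)|\leq M'^{-15}/2$. The perturbation $K_{\Lambda_{M'}}(k+ze)-K_{\Lambda_{M'}}(k)$ is $O(M'|z|)$. By Proposition \ref{pp}, the compression of $K_{\Lambda_{M'}}(k+ze)-\lambda$ to $\ker P_{M'}$ then has an inverse of norm $O(M'^{15})$. By (\ref{flat}), the Schur complement on $\operatorname{Ran}P_{M'}$ is
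\begin{equation}\label{schur}
\lambda(k)-\lambda+\Theta(z,\lambda),\qquad\|\Theta(z,\lambda)\|\lesssim\tau_{M'}+M'^{17}|z|^2.
\end{equation}
Here $\Theta$ is holomorphic, and it is self-adjoint for real arguments. In particular, by continuity in $z$:
\begin{itemize}
\item[$(*)$] $K_{\Lambda_{M'}}(k+ze)$ has exactly $\nu$ eigenvalues within $M'^{-15}/2$ of $\lambda(k)$, and they lie within $O(\tau_{M'}+M'^{17}|z|^2)$ of $\lambda(k)$.
\end{itemize}

\begin{lem}\label{continue}
For $z\in G$, $K_{\Lambda_N}[z]$ has exactly $\nu$ eigenvalues in $\cD(z)$, and none on its boundary. If $|t|\leq h$, $k=k_0+te\in S$ and $|z-t|\leq10y$, they are the eigenvalues given by $(*)$ for this $k$ and $M'=N$.
\end{lem}
{\bf Proof.} Use (\ref{schur}) with $k=k_0$ and $M'=M$. For $z\in G$ and $\lambda\in\cD(z)$, this bound and Cauchy's estimate give
\[\|\Theta\|\lesssim M^{17}h^2,\qquad\|\im\Theta\|\lesssim M^{17}h\im z+M^{32}h^2|\im\lambda|.\]
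On the vertical sides of $\cD(z)$ the first quantity is $o(|\lambda-\lambda_0|)$. On the horizontal sides the second is $o(|\im\lambda|)$. Hence $\|(K_{\Lambda_M}[z]-\lambda)^{-1}\|\leq N^{41}$ on $\partial\cD(z)$.

Apply Corollary \ref{patch} with $Q=\Lambda_M$ for $|s_0|\leq M/2$, and with the outer blocks otherwise. It shows that $K_{\Lambda_N}[z]$ has no eigenvalue on $\partial\cD(z)$. The number of eigenvalues in $\cD(z)$ is therefore constant on $G$.

For $z=iy$ we have $\|\Theta\|\lesssim M^{17}y^2$. So the same argument excludes all $\lambda\in\cD(iy)$ with $|\lambda-\lambda_0|\geq N^{-15}/2$. By $(*)$ with $M'=N$, the remaining disc contains $\nu$ eigenvalues. They are within $O(N^{17}y^2)$ of $\lambda_0$, hence in $\cD(iy)$. The constant number is thus $\nu$.

Now let $k=k_0+te\in S$. Then $|\lambda(k)-\lambda_0|\lesssim h$, and $\lambda(k)$ is within $\tau_M$ of an eigenvalue of $K_{\Lambda_M}[t]$. By $(*)$ at $k_0$ with $M'=M$, we get $|\lambda(k)-\lambda_0|\lesssim M^{17}h^2=o(h^{3/2})$. For $z\in G$ with $|z-t|\leq10y$, the $\nu$ eigenvalues given by $(*)$ at $k$ with $M'=N$ are within $O(N^{17}y^2)$ of $\lambda(k)$. So they lie in $\cD(z)$.\ep

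\medskip
We shall use the two constants theorem, \cite{ran}, for half discs and rectangles. Let $F$ be holomorphic in such a domain and continuous on its closure, with $|F|\leq A$. If $|F|\leq A\epsilon$, $\epsilon\leq1$, on a part of the boundary whose harmonic measure seen from $z$ is $\theta$, then $|F(z)|\leq A\epsilon^\theta$.

\begin{lem}\label{constant}
There are $c>0$, independent of $N$, and $\lambda_1\in\cD(ih/4)$ such that $K_{\Lambda_N}[z]$ has an eigenvalue within $\tau_N^c$ of $\lambda_1$ whenever $|z-ih/4|\leq h/8$.
\end{lem}
{\bf Proof.} Let $\mu_1(z),\dots,\mu_\nu(z)$ be the eigenvalues of Lemma \ref{continue}, and put
\[\mu(z)=\frac1\nu\sum_j\mu_j(z),\qquad\Phi(z)=\prod_j(\mu_j(z)-\mu(z)).\]
These functions are holomorphic and bounded in the interior of $G$. By Lemma \ref{continue}, they extend in the same way to the discs $|z-t|<10y$ for all $t$ in
\[A:=\{t\in[-h/2,h/2];\ k_0+te\in S\}.\]
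At $t\in A$ we have $\mu'(t)=\nu^{-1}\tr(P_N\,e\cdot\nabla K\,P_N)$. Proposition \ref{pp} and (\ref{flat}) give $|\mu'(t)|+|\Phi(t)|\lesssim\tau_N$. At distance at least $y/2$ from the boundary of $G$ or of a disc, $\mu'=O(1/y)$. Powers of $N$ will be absorbed into powers of $\tau_N$.

Divide $[-h/2,h/2]$ into equal intervals with length in $[y,2y]$. Call such an interval $I$ good if $|I\cap A|\geq|I|/2$. By Lemma \ref{line}, the good intervals have total length at least $h/2$. For a good $I$, apply the two constants theorem in the upper half disc of radius $9y$ centered at a point of $I\cap A$. We obtain $|\mu'|+|\Phi|\leq\tau_N^{c_1}$ on $I+iy$.

Apply the theorem again in the rectangle $|\re z|\leq h/2$, $y\leq\im z\leq h/2$, at least half of whose base is covered by these segments. This gives $|\mu'|+|\Phi|\leq\tau_N^{c_2}$ for $|z-ih/4|\leq h/8$. The constants $c_1,c_2>0$ do not depend on $N$. The claim follows with $\lambda_1=\mu(ih/4)$, which lies in the convex set $\cD(ih/4)$.\ep

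\subsubsection{Comparison with the Bound of Thomas}

\noindent{\bf End of the proof of Proposition \ref{noflat}:} Let $\Pi$ be the projection onto the sites of $\Lambda_N$ with $|n\cdot e|\leq W$ and $|E_s[0]|\leq W^2$. These sites satisfy $|n|\lesssim N^{1/2}$, so
\begin{equation}\label{rank}
J:=\operatorname{rank}\Pi\lesssim N^{1/2}W^3=N^{1/2+12\delta}.
\end{equation}
This is where the restriction $d\leq2$ is essential. Put $\beta=3W^2$, and let
\begin{align*}
\Omega&=\{z;\ \im z>h/4,\ |z-ih/4|<2(R+1)q\},\\
\tilde G(z)&=(K_{\Lambda_N}[z]+\beta\Pi-\lambda_1)^{-1}.
\end{align*}
For $z\in\overline\Omega$ and $|n\cdot e|\leq W$ we have $|E_s[z]-E_s[0]|\lesssim qW=o(W^2)$. After the addition of $\beta\Pi$, none of these sites is resonant. Hence any set $B(s_0,N^\delta)\cap\Lambda_N$ which still contains a resonant site contains one with $|n\cdot e|>W$. On such a set the numbers (\ref{imag}), with $\lambda=\lambda_1$, have one sign and modulus at least $h$. Lemma \ref{velocity}.3 and Corollary \ref{patch} give $\|\tilde G(z)\|\leq N^4$ on $\overline\Omega$. The determinant on $\operatorname{Ran}\Pi$
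\[F(z):=\det\big(1-\beta\Pi\tilde G(z)\Pi\big)\]
is therefore holomorphic near $\overline\Omega$, with $|F|\leq N^{5J}$.

{\it Lower bound at one point.} As $n\cdot e\in q^{-1}\bZ$, we can choose $z_*\in\Omega$ with $|\re z_*|\lesssim1/q$ and $\im z_*=(R+1)q$, such that
\[|(n+k_0)\cdot e+|e|^2\re z_*|\geq1/(2q)\quad\mbox{for all }n\in\Gamma^*.\]
Then $|\im E_s[z_*]|\geq R+1$ for all $s$, so no site is resonant. The inverse of $1-\beta\Pi\tilde G(z_*)\Pi$ is $1+\beta\Pi(K_{\Lambda_N}[z_*]-\lambda_1)^{-1}\Pi$, whose norm is at most $1+2\beta$. Thus $|F(z_*)|\geq N^{-J}$.

{\it Upper bound on a segment.} Let $z\in[-h/8,h/8]+ih/4$, a segment of $\partial\Omega$. Lemma \ref{constant} provides a unit vector $\varphi$ with $\|(K_{\Lambda_N}[z]-\lambda_1)\varphi\|\leq\tau_N^c$. Hence
\[\|\varphi-\beta\tilde G(z)\Pi\varphi\|\leq N^4\tau_N^c.\]
It follows that $\|\Pi\varphi\|\geq N^{-5}$, and that $1-\beta\Pi\tilde G(z)\Pi$ has a singular value at most $N^9\tau_N^c$. So $|F(z)|\leq N^{5J+9}\tau_N^c$ on this segment.

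The harmonic measure of the segment seen from $z_*$ is $\gtrsim h/q$. The two constants theorem now gives
\[\frac hq\,N^{1-2\delta}\lesssim(J+1)\log N.\]
By (\ref{rank}) this means $N^{11/20-5\delta}\lesssim N^{1/2+12\delta}\log N$. Since $17\delta<1/20$, it is false for large $N$.\ep

\medskip
\noindent{\bf End of the proof of Theorem \ref{main}:} Point 1 is Proposition \ref{pp}. Point 2 combines Lemma \ref{fh} and Proposition \ref{noflat}. For point 3, let $Z\subset[0,\omega]$ be a Borel set of measure zero. On each branch, the coarea formula gives
\[\int_{S\cap\ell^{-1}(Z)}|\nabla\ell(k)|\,dk=0.\]
As $\nabla\ell\neq0$ almost everywhere on $S$, the set $\{k\in S;\ \lambda(k)\in Z\}$ has measure zero. There are countably many branches, so for almost every $k$ no eigenvalue of $K(k)$ lies in $Z$. By point 1, $1_Z(K(k))=0$ for almost every $k$, that is, $1_Z(K)=0$. By periodicity of the spectrum, $K$ is purely absolutely continuous, and so is $U$.\ep

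\section{Applications}\label{app}

We now draw some dynamical and spectral consequences of Theorem \ref{main}.

\subsection{Ballistic Transport}

Let ${\bf v}$ be the fibered operator on $L^2(\bR^d)$ which acts as $v(k,\lambda)$ on the eigenspace of $U_k(T)$ with eigenvalue $e^{-iT\lambda}$. By Theorem \ref{main}, it is a $d$-tuple of commuting self-adjoint operators whose joint kernel is trivial. The following extends to driven crystals the ballistic motion established in \cite{ak}.

\begin{cor}\label{ballistic}
For every unit vector $\psi\in L^2(\bR^d)$, the distribution of $x/t$ in the state $U(t)\psi$ converges weakly, as $t\to\infty$, to the distribution of ${\bf v}$ in the state $\psi$. In particular,
\[\lim_{\epsilon\to0}\limsup_{t\to\infty}\|1_{\{|x|\leq\epsilon t\}}U(t)\psi\|=0.\]
\end{cor}
{\bf Proof.} Fix $\xi\in\bR^d$ and $\epsilon>0$. Let $K(k)\varphi=\lambda\varphi$, with $k$ as in Theorem \ref{main} and $v=v(k,\lambda)$. The vector $\xi\cdot(\nabla K-v)\varphi$ is orthogonal to $\ker(K(k)-\lambda)$. So it lies within $\epsilon$ of $(K(k)-\lambda)\chi$ for some finitely supported $\chi$. Hence
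\[\big\|(K(k+\xi/t)-\lambda-\xi\cdot v/t)(\varphi-\chi/t)\big\|\leq\epsilon/t+O(t^{-2}).\]
Duhamel's formula on $[0,t]$ gives
\[U_{k+\xi/t}(t)\varphi(0)=e^{-i\xi\cdot v}U_k(t)\varphi(0)+O(\epsilon)+o(1).\]
The vectors $\varphi(0)$ are total in the fiber, and $U_{k+\xi/t}(t)$ is the fiber of $e^{-i\xi\cdot x/t}U(t)e^{i\xi\cdot x/t}$. Since $e^{-i\xi\cdot x/t}\to1$ strongly, dominated convergence shows that $U(t)^*e^{-i\xi\cdot x/t}U(t)\to e^{-i\xi\cdot{\bf v}}$ strongly. L\'evy's continuity theorem concludes the proof, as the limit distribution has no atom at $0$.\ep

\subsection{Location of the Spectrum}

\begin{cor}
The spectrum $\sigma(U)=\sigma_{ac}(U)$ is the whole unit circle.
\end{cor}
{\bf Proof.} By strong continuity in $k$, $\sigma(U_k(T))\subset\sigma(U)$ for all $k\in\bR^d$. Take $k=r\xi$, where $\xi$ is a unit vector orthogonal to no non zero element of $\Gamma^*$. Expand $e^{iT(D+k)^2}U_k(T)1$ in its Dyson series and $V$ in its Fourier series in $x$. These expansions converge absolutely, uniformly in $r$. In each non trivial term the innermost time integral contains a factor $e^{2irt\,\xi\cdot j}$ with $j\neq0$, so it tends to zero as $r\to\infty$. Hence $\|(U_k(T)-e^{-iTr^2})1\|\to0$. Let $r\to\infty$ with $e^{-iTr^2}$ equal to a given point of the circle.\ep

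\subsection{Alternating Fields and Shaken Lattices}

\begin{cor}\label{ac}
Let $V$ be as in Section \ref{models}, and let ${\cal E}:\bR\to\bR^d$ be real analytic and $T$-periodic with zero mean. The Floquet operator of
\[-\Delta+V(x,t)+{\cal E}(t)\cdot x\]
is purely absolutely continuous, and all states propagate ballistically in the sense of Corollary \ref{ballistic}.
\end{cor}
{\bf Proof.} Let $A$ be the periodic primitive of ${\cal E}$ with zero mean, and let $X(t)=2\int_0^tA$, which is periodic too. The gauge transformation $e^{iA(t)\cdot x}$ turns the Hamiltonian into $(D-A(t))^2+V$. Up to a scalar phase, the translation by $X(t)$ turns this into the driven crystal $-\Delta+V(x-X(t),t)$. Both transformations are $T$-periodic, and they change the position by a bounded amount.\ep

\begin{rems}
i) The exact dynamic localization of \cite{dk} is therefore a feature of the tight binding approximation. For an analytic crystal in dimension one or two, no amplitude of the field produces a flat band.\\
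ii) A tensor product of unitary operators is purely absolutely continuous as soon as one factor is. The spectral statement of Corollary \ref{ac} thus extends to separable shaken optical lattices in any dimension.\\
iii) For $d\geq3$ the rank in (\ref{rank}) is at least of order $N$. It can no longer be compensated by the decay of the eigenvectors, and the general case remains open.
\end{rems}

\end{document}
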